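\documentclass{amsart}

\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\M{\mathbb{M}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\Ws{\mathrm{W}^*}
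\newcommand\tri{\chi_g^{\triangle}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sa}{sa}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\begin{document}

\title{On a Sinai factor theorem for free entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Voiculescu's microstates and non-microstates free entropies are now known to differ. We show that the two theories nevertheless share an analog of Sinai's factor theorem. If a self-adjoint $m$-tuple $X$ has finite microstates free entropy, or finite free Fisher information, then $\Ws(X)$ contains a free semicircular $m$-tuple, and hence a copy of $L(\F_m)$. The semicircular family is a triangular function of $X$ and realizes the free Talagrand and information-cost inequalities. No convexity or smoothness is assumed. A relative version produces operators that are exactly free from a given subalgebra. As an application, every amenable subalgebra of $L(\F_\infty)$ is free from some Haar unitary, as predicted by Popa's weak free complementation conjecture.
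\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical motivation}

Voiculescu gave two ways to measure the randomness of a self-adjoint tuple $X=(X_1,\dots,X_m)$ in a tracial von Neumann algebra. The microstates entropy $\chi$ records the volume of matrix approximations \cite{V2}. The non-microstates entropy $\chi^*$ is built from the free Fisher information $\Phi^*$, which is defined by integration by parts \cite{V5}. One always has $\chi\le\chi^*$ \cite{BCG}. OpenAI recently showed that the inequality can be strict when both sides are finite \cite{OAIentropy}, and Jekel traced the gap to a mismatch between the classical and free Wasserstein distances \cite{Jekel}.

A main reason to hope for equality was to understand what these quantities say about the algebra $\Ws(X)$. For $m\ge2$, finiteness of $\chi$ rules out property $\Gamma$, Cartan subalgebras, and tensor decompositions \cite{V3,Ge}. Some of these conclusions were obtained from hypotheses on conjugate variables in \cite{DabGamma,DI}. Such theorems say that $\Ws(X)$ lacks a feature that free group factors also lack. They do not produce any freely independent elements of $\Ws(X)$.

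Free transport does produce such elements. Guionnet and Shlyakhtenko \cite{GS} found a change of variables from $X$ to a semicircular family when $X$ has the free Gibbs law of a nearly quadratic potential. This was extended to classes of uniformly convex potentials in \cite{DGS,JekelTransport}; the map in \cite{JekelTransport} is triangular and witnesses the Talagrand inequality. These maps are invertible. That cannot be expected in general, since Brown \cite{Brown} found tuples with finite $\chi$ that do not generate free group factors. For general $X$, the Talagrand inequalities of \cite{HU,DabPath} give a semicircular family near $X$, but only in a larger algebra.

Ergodic theory suggests what should remain true without convexity. An ergodic transformation with positive entropy need not be Bernoulli, but by Sinai's theorem it has a Bernoulli factor \cite{Sinai}; see \cite{Seward} for general groups. The free analog would say that finite free entropy forces $\Ws(X)$ to contain a free group factor. This is a case of the von Neumann problem for $\mathrm{II}_1$ factors, which asks whether every nonamenable one contains $L(\F_2)$ (compare \cite{GL}). The difficulty lies in obtaining exact freeness. Approximate freeness is available in every $\mathrm{II}_1$ factor, including the hyperfinite one \cite{Popa}.

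\subsection{Main results}

We prove this analog of Sinai's theorem in both the microstates and the non-microstates settings. As in \cite{Jekel}, we normalize relative to the Gaussian:
\begin{equation} \label{eq: Gaussian versions}
\chi_g(X)=\frac12\norm{X}_2^2-\chi(X)+\frac m2\log(2\pi),\qquad \Phi_g^*(X)=\Phi^*(X)-2m+\norm{X}_2^2.
\end{equation}
Both quantities lie in $[0,\infty]$ and vanish for a standard semicircular family.

\begin{theorem} \label{thm: main}
Let $X$ be a self-adjoint $m$-tuple in a tracial von Neumann algebra. Suppose that $\chi(X)>-\infty$ or that $\Phi^*(X)<\infty$. Then there is a standard free semicircular family $S=(S_1,\dots,S_m)$ such that
\begin{enumerate}[(1)]
\item $S_j\in\Ws(X_1,\dots,X_j)$, and $S_j$ is free from $\Ws(X_1,\dots,X_{j-1})$, for each $j$;
\item $\norm{X-S}_2^2\le\min\bigl(2\chi_g(X),\,\Phi_g^*(X)\bigr)$.
\end{enumerate}
In particular, $L(\F_m)\subseteq\Ws(X)$.
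\end{theorem}

A semicircular pair satisfies both hypotheses. So although the two theories disagree numerically, they detect the same property of a von Neumann algebra.

\begin{corollary}
For a tracial von Neumann algebra $M$, the following are equivalent:
\begin{enumerate}[(1)]
\item $M$ contains a self-adjoint pair with $\chi>-\infty$.
\item $M$ contains a self-adjoint pair with $\Phi^*<\infty$.
\item $M$ contains a unital copy of $L(\F_2)$.
\end{enumerate}
\end{corollary}

\begin{remark}
The Fisher information is finite for $X+t^{1/2}S$, where $X$ is arbitrary, $t>0$, and $S$ is a semicircular family free from $X$ \cite{V5}. It is finite for every bounded solution of the Schwinger--Dyson equation of a polynomial potential, convex or not. It is also finite for $q$-Gaussian families, for all $-1<q<1$ \cite{MS}. Theorem \ref{thm: main} applies to all of these, and in particular to the counterexample in \cite{Jekel}. The matrix models of that example can therefore be moved to microstates of a semicircular family by a displacement of at most $(\Phi_g^*)^{1/2}+o(1)$. This is compatible with the Wasserstein lower bound in \cite{Jekel}, because the resulting matrices need not be close in distribution to GUE matrices.
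\end{remark}

Theorem \ref{thm: main} comes from a relative version. The conditional quantities appearing in it are recalled in \S\ref{subsec: free entropy}.

\begin{theorem} \label{thm: relative}
Let $B=\Ws(Y)$ be diffuse, where $Y$ is a finite or countable bounded self-adjoint family. Let $X$ be a self-adjoint $m$-tuple with $\chi_g(X\mid Y)<\infty$ or $\Phi_g^*(X:B)<\infty$. Then there are standard semicircular operators $S_j\in\Ws(B,X_1,\dots,X_j)$, with $S_j$ free from $\Ws(B,X_1,\dots,X_{j-1})$, such that
\begin{equation}
\norm{X-S}_2^2\le\min\bigl(2\chi_g(X\mid Y),\,\Phi_g^*(X:B)\bigr).
\end{equation}
In particular, $B\subseteq B*L(\F_m)\subseteq\Ws(B,X)$.
\end{theorem}

Popa asked whether maximal amenable subalgebras of free group factors are freely complemented. His \emph{weak free complementation conjecture} predicts at least a Haar unitary that is free from the subalgebra. Boschert, Davis, and Hiatt \cite{BDH} verified it for the known examples of maximal amenable MASAs. Theorem \ref{thm: relative} lets us treat all amenable subalgebras at once.

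\begin{theorem} \label{thm: weak FC}
For every amenable von Neumann subalgebra $B\subseteq L(\F_\infty)$, there is a Haar unitary in $L(\F_\infty)$ that is free from $B$.
\end{theorem}

By the recent isomorphism $L(\F_n)\cong L(\F_\infty)$ for $n\ge2$ \cite{OAIiso} (see also \cite{Shl26}), the same then holds in every free group factor. None of our proofs use that isomorphism.

\begin{remark}
We do not know whether $\chi^*(X)>-\infty$, which is weaker than either hypothesis of Theorem \ref{thm: main}, suffices to produce a free group factor. We also do not settle the large deviations problem discussed in \cite{Jekel}, namely whether the $\limsup$ in the definition of $\chi$ can be replaced by a $\liminf$.
\end{remark}

\subsection{Proof techniques}

It suffices to treat a single operator $X$ over a diffuse algebra $B$. Choose a continuous increasing family of projections $(p_t)_{t\in[0,1]}$ generating a maximal abelian subalgebra of $\Ws(B,X)$. We regard $X$ as a matrix whose upper left corner $p_tXp_t$ is revealed at time $t$. The new information in a short interval $(s,t]$ is essentially the thin column $p_sX(p_t-p_s)$. The proof has three parts:
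\begin{enumerate}[(1)]
\item An operator whose columns have conditional mean zero and conditional covariance $\tau$ is semicircular and free from $B$.
\item The columns of $X$ can be centered and rescaled in this way if a certain \emph{triangular entropy} $\tri$ is finite.
\item $\tri$ is bounded both by $\chi_g$ and by $\frac12\Phi_g^*$.
\end{enumerate}

Item (1) is a L\'evy-type characterization; compare the one for free Brownian motion in \cite{BCG}. We prove it by Lindeberg replacement, a method used for random matrices in \cite{Chatterjee}. Thin columns do not have small operator norm, so terms of every order contribute. However, a column enters only through its quadratic forms, as is familiar for sample covariance matrices \cite{BZ}. Maximality of the abelian subalgebra makes these quadratic forms asymptotically scalar. This is why second moments are enough to give exact freeness.

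For item (2), the conditional covariance is a positive functional on an algebra of adapted processes. We discard its singular part and multiply by the inverse square root of the density of its normal part. The triangular entropy controls the logarithmic determinant of this density, as in Szeg\H{o}'s theorem. Operator-algebraic forms of that theorem go back to Arveson \cite{Arveson}, and Austin \cite{Austin} has related them to entropy. The resulting map is a free version of the Knothe--Rosenblatt map, which underlies Talagrand's proof of his inequality \cite{Talagrand}. There is no differential equation to solve, so no convexity is needed.

For item (3), the microstates bound is a Gaussian change of variables with a block triangular Jacobian. The Fisher information bound imitates the transport proof of the log-Sobolev inequality in \cite{CE}.

To prove Theorem \ref{thm: weak FC}, we conjugate infinitely many GUE matrices so that the microstates of $B$ are in a fixed position. At any given precision this costs only a bounded amount of entropy, because the unitary group has a net of size $e^{O(n^2)}$. The comparison of one such net with a large number of matrices is also central to \cite{OAIentropy,Jekel}. Here it yields a sparse series in the generators that has finite entropy relative to $B$.

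\subsection{Organization}

\begin{itemize}
\item \S\ref{sec: preliminaries} collects definitions and known inequalities.
\item \S\ref{sec: Levy} proves the characterization of free semicircular operators by their columns.
\item \S\ref{sec: triangular} defines the triangular entropy, constructs the transport, and proves the two upper bounds.
\item \S\ref{sec: conclusion} deduces the main theorems.
\end{itemize}

\subsection*{Acknowledgements and AI Declaration}

This paper was written by an AI model, taking \cite{Jekel} as its starting point.

\section{Preliminaries} \label{sec: preliminaries}

\subsection{Tracial von Neumann algebras}

Throughout, $(M,\tau)$ is a von Neumann algebra with separable predual and a faithful normal tracial state. Subalgebras contain the unit. We write $\ip{x,y}=\tau(x^*y)$ and $\re x=(x+x^*)/2$. The trace-preserving conditional expectation onto $B$ is $E_B$. For tuples, $\norm{X}_2^2=\sum_j\norm{X_j}_2^2$.

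\begin{notation}[Flags] \label{not: flags}
Let $A\subseteq M$ be diffuse and abelian. Fix a trace-preserving identification $A=L^\infty[0,1]$, and let $p_t=1_{[0,t]}$. Let $\cD_k$ be the set of dyadic intervals $(s,t]\subseteq(0,1]$ of length $2^{-k}$. For a dyadic interval $I=(s,t]$ and $x\in L^2(M)$, put
\begin{equation}
e_I=p_t-p_s,\qquad p_I=p_s,\qquad x_I=p_Ixe_I.
\end{equation}
\end{notation}

\begin{observation} \label{obs: pinching}
For $r\in\{1,2\}$ and $y\in L^r(M)$, the convergence theorem for decreasing conditional expectations gives
\begin{equation}
\sum_{J\in\cD_k}e_Jye_J\longrightarrow E_{A'\cap M}[y]\quad\text{in }L^r(M).
\end{equation}
In particular, if $A$ is maximal abelian, then
\begin{equation} \label{eq: pinching}
\lim_{k\to\infty}\sum_{J\in\cD_k}\norm{e_Jye_J}_1=\norm{E_A[y]}_1\quad\text{for }y\in L^1(M).
\end{equation}
In that case $A$ is also maximal abelian in any tracial free product $M*N$. Indeed, $L^2(M*N)\ominus L^2(M)$ is a multiple of the bimodule $L^2(M)\otimes L^2(M)$, on which the projections $\sum_Je_J\otimes e_J$ tend strongly to zero.
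\end{observation}

\subsection{Classical entropy and Wasserstein distance}

Equip $\M_n$ with the normalized trace $\tr_n$. Let $\gamma_m^{(n)}$ be the GUE measure on $(\M_n)_{\sa}^m$, with density proportional to $\exp(-n^2\norm{x}_2^2/2)$. For a random tuple $V$, let $h_g^{(n)}(V)$ be $n^{-2}$ times the relative entropy of its distribution with respect to $\gamma_m^{(n)}$. Let $W_2$ be the classical Wasserstein distance for $\norm{\cdot}_2$. The following facts are needed only for Theorem \ref{thm: weak FC}.

\begin{proposition} \label{prop: classical}
Let $V,V'$ be random self-adjoint $n\times n$ matrices, and let $S^{(n)}$ be an independent GUE matrix.
\begin{enumerate}[(1)]
\item $W_2(V,S^{(n)})^2\le2h_g^{(n)}(V)$.
\item If $0<\sigma\le1$ and $\mathbb E\norm{V}_2^2=\mathbb E\norm{V'}_2^2=1-\sigma^2$, then
\[
h_g^{(n)}(V+\sigma S^{(n)})\le h_g^{(n)}(V'+\sigma S^{(n)})+\sigma^{-1}W_2(V,V').
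\]
\item For a Borel set $\Gamma$, we have $-\mathbb P(V\in\Gamma)\log\gamma_1^{(n)}(\Gamma)\le n^2h_g^{(n)}(V)+\log2$.
\end{enumerate}
\end{proposition}

Item (1) is Talagrand's inequality \cite{Talagrand}. Item (2) follows from the HWI inequality \cite{OV}, \cite[Corollary 20.13]{Villani}, because the Fisher information of $V+\sigma S^{(n)}$ relative to $\gamma_1^{(n)}$ is at most $n^4(\sigma^{-2}-1)$. Item (3) follows from the data processing inequality.

\subsection{Free Fisher information and free entropy} \label{subsec: free entropy}

\begin{definition}[{\cite{V5}}]
Let $X\in M_{\sa}$ and $B\subseteq M$. A \emph{conjugate variable} for $X$ over $B$ is an element $\xi\in L^2(\Ws(B,X))$ such that
\begin{equation} \label{eq: conjugate}
\tau(\xi b_0Xb_1\cdots Xb_r)=\sum_{i=1}^r\tau(b_0X\cdots Xb_{i-1})\,\tau(b_iX\cdots Xb_r)
\end{equation}
for all $r\ge0$ and $b_0,\dots,b_r\in B$. For an $m$-tuple $X$, let $\xi_j$ be the conjugate variable for $X_j$ over $\Ws(B,X_i:i\ne j)$, and set
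\[
\Phi_g^*(X:B)=\sum_{j=1}^m\norm{\xi_j-X_j}_2^2.
\]
The value is $\infty$ if some $\xi_j$ does not exist.
\end{definition}

Conjugate variables are unique and self-adjoint. By the Kaplansky density theorem, it suffices to check \eqref{eq: conjugate} on a unital $*$-algebra generating $B$. Taking $B=\C$ recovers $\Phi_g^*(X)$. A standard semicircular operator free from $B$ is its own conjugate variable over $B$ \cite[\S3]{V5}.

The next definition is the Gaussian form of Shlyakhtenko's relative microstates entropy \cite{Shl02}.

\begin{definition}
Let $X$ be a self-adjoint $m$-tuple and $Y$ a finite or countable bounded self-adjoint family. Let $R>\norm{(X,Y)}_\infty$, and let $\cO$ be a neighborhood of the law of $(X,Y)$, specified by finitely many moments. Let $\Gamma_R^{(n)}(\cO)$ be the set of self-adjoint families $(x,y)$ in $\M_n$ that are bounded by $R$ and have law in $\cO$. Set
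\[
\chi_g(X\mid Y)=\inf_R\,\sup_{\cO}\,\liminf_{n\to\infty}\,\inf_y\left(-\frac1{n^2}\log\gamma_m^{(n)}\{x:(x,y)\in\Gamma_R^{(n)}(\cO)\}\right).
\]
\end{definition}

For empty $Y$, this is the quantity $\chi_g(X)$ in \eqref{eq: Gaussian versions}, since $\norm{x}_2$ is nearly constant on a small microstate space.

\begin{lemma} \label{lem: chain}
Let $B=\Ws(Y)$ and $B_j=\Ws(B,X_1,\dots,X_{j-1})$. Then
\[
\sum_{j=1}^m\Phi_g^*(X_j:B_j)\le\Phi_g^*(X:B),\qquad \sum_{j=1}^m\chi_g(X_j\mid Y,X_1,\dots,X_{j-1})\le\chi_g(X\mid Y).
\]
\end{lemma}

\begin{proof}
The conjugate variable for $X_j$ over $B_j$ is $E_{B_{j+1}}[\xi_j]$, which gives the first inequality. For the second, fix $R$ and a neighborhood for each term on the left, and let $\cO$ impose all these conditions. Integrating successively in $x_m,\dots,x_1$ bounds the measure for $\cO$ by the product of the $m$ maximal measures. Now use superadditivity of $\liminf$.
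\end{proof}

\begin{theorem}[{\cite{BV,V5}}] \label{thm: one variable}
A single self-adjoint operator $X$ satisfies $2\chi_g(X)\le\Phi_g^*(X)$. If $\chi_g(X)<\infty$, then $\Ws(X)$ is diffuse, and the increasing function $S$ of $X$ with the standard semicircular distribution satisfies $\norm{X-S}_2^2\le2\chi_g(X)$.
\end{theorem}

These are the one-variable free log-Sobolev inequality of Voiculescu and the Talagrand inequality of Biane and Voiculescu.

\section{Detection of freeness} \label{sec: Levy}

\begin{assumption} \label{ass: filtration}
Let $A\subseteq M$ be diffuse and maximal abelian, and use Notation \ref{not: flags}. Let $(M_t)$ be an increasing family of von Neumann subalgebras, indexed by the dyadic $t\in[0,1]$, with $A\subseteq M_0$. For $I=(s,t]$, write $M_I=M_s$.
\end{assumption}

\begin{proposition} \label{prop: Levy}
Under Assumption \ref{ass: filtration}, let $S\in L^2(M)$ be self-adjoint, with $E_A[S]=0$ and $p_tSp_t\in L^2(M_t)$ for dyadic $t$. Suppose that for every dyadic interval $I$ and every $f\in M_I$,
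\begin{equation} \label{eq: white}
\tau(fS_I)=0,\qquad \tau(S_I^*fS_I)=|I|\,\tau(fp_I).
\end{equation}
Then $S$ is bounded, and it is a standard semicircular operator free from $M_0$.
\end{proposition}

We keep these hypotheses for the rest of the section.

\subsection{Quadratic forms of thin columns}

Let $T$ be a standard semicircular operator free from $M$. We work in $M*\Ws(T)$, where $A$ is still maximal abelian by Observation \ref{obs: pinching}. For $I=(s,t]$, define
\begin{equation}
N_I=\Ws(M_s,\,T-p_tTp_t),\qquad H_I=p_sSp_s+T-p_tTp_t\in L^2(N_I).
\end{equation}
Thus $H_I$ uses $S$ before time $s$ and $T$ after time $t$. If $J\subseteq I$, then $N_I\subseteq N_J$. Indeed, for $t'\le t$ and $T'=T-p_{t'}Tp_{t'}$, we have $T-p_tTp_t=T'-p_tT'p_t$.

\begin{lemma} \label{lem: both white}
For $U\in\{S,T\}$ and $f\in N_I$,
\begin{equation} \label{eq: both white}
E_A[fU_I]=0,\qquad E_A[U_I^*fU_I]=\tau(fp_I)e_I.
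\end{equation}
Consequently, $\norm{fU_I}_2=|I|^{1/2}\norm{fp_I}_2$.
\end{lemma}

\begin{proof}
We first check that $U$ satisfies \eqref{eq: white} for all $f\in N_I$. For $U=S$, this holds because $E_M[f]\in M_I$ whenever $f\in M_I*\Ws(T)$.

For $U=T$, write $I=(s,t]$ and $T'=T-p_tTp_t$. We may assume that $f$ is a product of elements of $M$ and copies of $T'$. The two traces in question equal $\tau(Tw)$, with $w=e_Ifp_I$ and $w=p_Ifp_ITe_I$ respectively. Apply \eqref{eq: conjugate} for $T$ over $M$. An occurrence $w=w'T'w''$ contributes
\[
\tau(w')\tau(w'')-\tau(w'p_t)\tau(p_tw''),
\]
which vanishes because $w'=p_tw'$ and $w''=w''p_t$. The only other contribution comes from the explicit $T$ in the second choice of $w$, and it equals $\tau(fp_I)\tau(e_I)$.

Now let $J\subseteq I$ be dyadic, so that $U_Ie_J=p_IU_J$. Apply the two trace identities on $J$ to the elements $fp_I$ and $p_Ifp_I$ of $N_J$. They give
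\[
\tau(fU_Ie_J)=0,\qquad \tau(U_I^*fU_Ie_J)=|J|\,\tau(fp_I).
\]
Since $U_Ie_J=0$ when $J$ is disjoint from $I$, this proves \eqref{eq: both white}.
\end{proof}

As $S$ is not yet known to be bounded, we use resolvents as test functions.

\begin{notation}
For self-adjoint $H\in L^2$, let $R(H)=(H-8i)^{-1}$. A \emph{word} $w(H)$ is a finite, possibly empty, product of factors $R(H)$, $R(H)^*$, and fixed contractions from $M_0$. Words are contractions, and the resolvent identity gives
\begin{equation} \label{eq: Lipschitz}
\norm{w(H)-w(H')}_r\le C_w\norm{H-H'}_r\quad\text{for }r=1,2.
\end{equation}
We abbreviate $w(H_J)\in N_J$ to $w^J$.
\end{notation}

\begin{lemma} \label{lem: Gram}
For every word $w$ and $U\in\{S,T\}$, as $k\to\infty$,
\begin{equation} \label{eq: Gram}
\sum_{J\in\cD_k}\norm{e_Jw^JU_J}_1\to0,\qquad \sum_{J\in\cD_k}\norm{U_J^*w^JU_J-\tau(w^Jp_J)e_J}_1\to0.
\end{equation}
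\end{lemma}

\begin{proof}
The maps $t\mapsto p_tSp_t$ and $t\mapsto p_tTp_t$ are uniformly continuous into $L^2$. By \eqref{eq: Lipschitz}, there are therefore numbers $\varepsilon_\ell\to0$ such that
\[
\norm{w^Jp_J-w^Ip_I}_2\le\varepsilon_\ell,\qquad \norm{p_Jw^Jp_J-p_Iw^Ip_I}_2\le\varepsilon_\ell
\]
whenever $J\subseteq I\in\cD_\ell$. Both differences belong to $N_J$. Recall that $U_Ie_J=p_IU_J$ and that $\norm{e_J}_2,\norm{U_J}_2\le|J|^{1/2}$. H\"older's inequality and Lemma \ref{lem: both white} give
\begin{align}
\norm{e_Jw^JU_J-e_J(w^IU_I)e_J}_1&\le|J|\,\varepsilon_\ell,\\
\norm{U_J^*w^JU_J-e_J(U_I^*w^IU_I)e_J}_1&\le|J|\,\varepsilon_\ell.
\end{align}
Also $|\tau(w^Jp_J)-\tau(w^Ip_I)|\le\varepsilon_\ell$.

Fix $\ell$. By \eqref{eq: both white}, the finitely many $L^1$ operators
\[
w^IU_I,\qquad U_I^*w^IU_I-\tau(w^Ip_I)e_I,\qquad I\in\cD_\ell,
\]
have zero expectation onto $A$. Applying \eqref{eq: pinching} to them shows that the two sums in \eqref{eq: Gram} have $\limsup$ at most $\varepsilon_\ell$ and $2\varepsilon_\ell$ respectively. Let $\ell\to\infty$.
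\end{proof}

\begin{lemma} \label{lem: truncation}
For $U\in\{S,T\}$, there are operators $\widehat U_J=p_J\widehat U_Je_J$ of norm at most $2$ such that $\sum_{J\in\cD_k}\norm{U_J-\widehat U_J}_1\to0$ and such that \eqref{eq: Gram} holds with $\widehat U_J$ in place of $U_J$.
\end{lemma}

\begin{proof}
Let $\widehat U_J=U_J1_{[0,4]}(U_J^*U_J)$. We have $y\le2|y-s|$ when $y>4$ and $0\le s\le1$. So the case $w=1$ of Lemma \ref{lem: Gram} gives
\[
\sum_J\norm{U_J-\widehat U_J}_2^2\le2\sum_J\norm{U_J^*U_J-\tau(p_J)e_J}_1\to0.
\]
By Cauchy--Schwarz, $\sum_J|J|^{1/2}\norm{U_J-\widehat U_J}_2\to0$. By H\"older's inequality, twice this last sum bounds $\sum_J\norm{U_J-\widehat U_J}_1$, as well as the change in either sum in \eqref{eq: Gram}.
\end{proof}

\subsection{Lindeberg replacement}

\begin{proof}[Proof of Proposition \ref{prop: Levy}]
Let $K_t=p_tSp_t+T-p_tTp_t$, so that $K_0=T$ and $K_1=S$. For $J=(s,t]$,
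\[
K_t=H_J+S_J+S_J^*+e_JSe_J,\qquad K_s=H_J+T_J+T_J^*+e_JTe_J.
\]
Since $E_A[S]=E_A[T]=0$, the $L^1$ norms of the diagonal terms sum to $o(1)$ by \eqref{eq: pinching}. Put $D_J^U=\widehat U_J+\widehat U_J^*$ and fix a word $w$. Telescoping, and using \eqref{eq: Lipschitz} and Lemma \ref{lem: truncation}, we get
\begin{equation} \label{eq: telescope}
\tau(w(S))-\tau(w(T))=\lim_{k\to\infty}\sum_{J\in\cD_k}\left[\tau\bigl(w(H_J+D_J^S)\bigr)-\tau\bigl(w(H_J+D_J^T)\bigr)\right].
\end{equation}

Expand each resolvent by
\[
R(H+D)=\sum_{r\ge0}(-R(H)D)^rR(H),
\]
do the same for adjoints, and split each $D_J^U$ into its two summands. The resulting terms are indexed by a set that does not depend on $k$, $J$, or $U$. The term with no insertions cancels in \eqref{eq: telescope}. Each insertion has two possible forms, has norm at most $2$, and brings an additional resolvent of norm at most $1/8$. Hence the terms have norm bounds $c_\alpha$, independent of $k$, $J$, $U$, with $\sum_\alpha c_\alpha<\infty$. A term with an insertion contains a factor $e_J$, so its trace is at most $c_\alpha|J|$ in absolute value. By dominated convergence, we may treat one term at a time.

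Write each insertion as $\widehat U_J\cdot e_J$ or as $e_J\cdot\widehat U_J^*$, and regroup cyclically. Up to sign, the trace of a term with $r\ge1$ insertions becomes $\tau(y_{1,J}^U\cdots y_{r,J}^U)$, where each factor has one of the forms
\[
e_Jv^Je_J,\qquad e_Jv^J\widehat U_J,\qquad \widehat U_J^*v^Je_J,\qquad \widehat U_J^*v^J\widehat U_J
\]
for a fixed word $v$. All factors have norm at most $4$. The first form does not depend on $U$. By Lemma \ref{lem: truncation}, the other three are approximated by $0$, $0$, and $\tau(v^Jp_J)e_J$, which do not depend on $U$ either. Thus $\sum_J\norm{y_{i,J}^S-y_{i,J}^T}_1\to0$ for each $i$, and the term contributes zero to \eqref{eq: telescope}.

We conclude that $\tau(w(S))=\tau(w(T))$ for all words. So $R(S)$ and $R(T)$ have the same joint $*$-distribution with $M_0$. In particular, the normal operator $R(S)$ is $*$-free from $M_0$ and has the same spectral measure as $R(T)$. The proposition follows by functional calculus.
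\end{proof}

\section{Triangular entropy} \label{sec: triangular}

\begin{assumption} \label{ass: main}
Let $B=\Ws(Y)$ be diffuse, let $X$ be a single self-adjoint operator, and let $M=\Ws(B,X)$. Choose a diffuse abelian subalgebra $A_0\subseteq B$ and a maximal abelian subalgebra $A\subseteq M$ containing $A_0$. Use Notation \ref{not: flags} for $A$, and set
\begin{equation}
M_t=\Ws(B,A,p_tXp_t).
\end{equation}
\end{assumption}

This is an instance of Assumption \ref{ass: filtration}. The algebra $A$ need not lie in $B$, but we will see that adjoining it costs nothing because it commutes with $A_0$.

\begin{definition} \label{def: triangular}
A \emph{triangular substitution} of level $k$ consists of a real linear combination $a$ of the projections $e_I$, together with elements
\[
u_I\in(p_IM_Ip_I)_{\sa},\qquad g_I\in p_IM_Ie_I,
\]
where $I$ ranges over $\cD_k$. It sends $X$ to
\begin{equation} \label{eq: substitution}
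X'=X+a+2\re\sum_{I\in\cD_k}\bigl[(\exp(u_I)-1)X_I+g_I\bigr].
\end{equation}
Its \emph{gain} is
\begin{equation} \label{eq: gain}
\frac12\norm{X}_2^2-\frac12\norm{X'}_2^2+2\sum_{I\in\cD_k}\tau(e_I)\tau(u_I).
\end{equation}
The \emph{triangular entropy} $\tri=\tri(X:B,(p_t))$ is the supremum of the gains.
\end{definition}

The substitution replaces the column $X_I$ by $\exp(u_I)X_I+g_I$, and the last term of \eqref{eq: gain} is its normalized log-Jacobian. We may raise the level without changing $X'$ or the gain, by setting $u_J=u_I$ and $g_J=g_Ie_J$ for $J\subseteq I$.

\subsection{Construction of the semicircular operator}

\begin{proposition} \label{prop: transport}
Under Assumption \ref{ass: main}, suppose that $\tri<\infty$. Then $M$ contains a standard semicircular operator $S$, free from $B$, with $\norm{X-S}_2^2\le2\tri$.
\end{proposition}

\begin{proof}
\emph{Step 1: Adapted processes.} Define closed subspaces of $L^2(M)$ by
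\[
\cH=\overline{\bigcup_k\sum_{I\in\cD_k}p_IL^2(M)e_I},\qquad \cK=\overline{\bigcup_k\sum_{I\in\cD_k}p_IM_Ie_I}.
\]
Both unions are increasing, and $\cK\subseteq\cH$. Since $A$ is maximal abelian, Observation \ref{obs: pinching} gives the orthogonal decomposition
\begin{equation} \label{eq: decomposition}
L^2(M)=\cH\oplus L^2(A)\oplus\{\zeta^*:\zeta\in\cH\}.
\end{equation}
Let $X_+$ and $x$ be the orthogonal projections of $X$ onto $\cH$ and $\cH\ominus\cK$ respectively.

Let $\cS$ be the $*$-algebra of step functions $f=\sum_{I\in\cD_k}f_I1_I$ on $(0,1]$, where $k$ is arbitrary and $f_I\in p_IM_Ip_I$. Define
\[
\pi(f)\zeta=\sum_If_I\zeta e_I\quad(\zeta\in\cH),\qquad \theta(f)=\sum_I|I|\,\tau(f_I).
\]
These expressions are unchanged by subdivision. The projections $\sum_{I\in\cD_k}p_I1_I$ form an approximate unit of $\cS$. It follows that $\pi$ is a nondegenerate $*$-representation, contractive for the supremum norm, and that $\theta$ is a positive trace of norm $\int_0^1t\,dt=1/2$. The subspace $\cK$ is invariant under $\pi$. So is the closed subspace
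\[
\cH_{\mathrm{ad}}=\{\zeta\in\cH:\zeta p_t\in L^2(M_t)\text{ for all dyadic }t\}.
\]
The space $\cH_{\mathrm{ad}}$ contains $\cK$ and $X_+=\lim_k\sum_{I\in\cD_k}X_I$. Hence it contains $x$.

Given a substitution, put $u=\sum u_I1_I$ and $g=\sum g_I$. By \eqref{eq: decomposition},
\[
\frac12\norm{X'}_2^2=\frac12\norm{E_A[X]+a}_2^2+\norm{\exp(\pi(u))X_++g}_2^2.
\]
Taking the infimum over $a$ and $g$ of all levels, and using that $\cK$ reduces $\pi$, we obtain
\begin{equation} \label{eq: variational}
\tri=\frac12\norm{X}_2^2+\sup_{u\in\cS_{\sa}}\left[2\theta(u)-\norm{\exp(\pi(u))x}_2^2\right].
\end{equation}

\emph{Step 2: The normal part of the covariance.} Let $\lambda$ be the GNS representation of $\theta$, and let $\mathcal N=(\pi\oplus\lambda)(\cS)''$. Both $\pi$ and $\theta$ extend normally to $\mathcal N$. The extension of $\theta$ is a trace, so its support $z$ is central. By the Radon--Nikodym theorem, there is a positive $C\in L^1(z\mathcal N,\theta)$ with
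\begin{equation} \label{eq: density}
\ip{x,\pi(f)x}=\theta(Cf)\quad\text{for }f\in z\mathcal N.
\end{equation}
By the Kaplansky density theorem, the supremum in \eqref{eq: variational} may be taken over $\mathcal N_{\sa}$.

For $r\ge1$, let $C_r=\max(r^{-1},\min(C,r))$. Here and below, functions of $C$ are computed in $z\mathcal N$. The choice $u=-r(1-z)-\frac12\log C_r$ gives
\[
\tri\ge\frac12\norm{X}_2^2-e^{-2r}\norm{x}_2^2-\theta(\log C_r+CC_r^{-1}).
\]
As $r$ increases from $1$ to $\infty$, the scalar function $\log c_r+c/c_r$ decreases from $c$ to $1+\log c\in[-\infty,\infty)$. By monotone convergence,
\begin{equation} \label{eq: Szego}
\tri\ge\frac12\norm{X}_2^2-\theta(1+\log C).
\end{equation}
Since $\tri<\infty$, the operator $C$ has full support $z$.

\emph{Step 3: Rescaling the columns.} By dominated convergence, $C^{1/2}C_r^{-1/2}\to z$ in $L^2(z\mathcal N,\theta)$. In view of \eqref{eq: density}, the limit
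\[
Z=\lim_{r\to\infty}\pi(C_r^{-1/2})x
\]
exists in $L^2(M)$. It lies in the invariant subspace $\cH_{\mathrm{ad}}\ominus\cK$, and it satisfies
\begin{equation} \label{eq: Z}
\ip{Z,\pi(f)Z}=\theta(f)\quad(f\in\mathcal N),\qquad \ip{Z,X}=\ip{Z,x}=\theta(C^{1/2}).
\end{equation}

Set $S=Z+Z^*$. Since $Z\in\cH_{\mathrm{ad}}$, we have
\[
E_A[S]=0,\qquad p_tSp_t=2\re(Zp_t)\in L^2(M_t),\qquad S_I=p_IZe_I.
\]
Let $f\in M_I$. From $Z\perp\cK$ we get $\tau(fS_I)=\ip{p_If^*e_I,Z}=0$. Applying \eqref{eq: Z} to the step function $p_Ifp_I1_I$ gives $\tau(S_I^*fS_I)=|I|\,\tau(fp_I)$. By Proposition \ref{prop: Levy}, $S$ is a standard semicircular operator free from $M_0\supseteq B$.

Finally, $2\sqrt c-1\ge1+\log c$, so \eqref{eq: Z} and \eqref{eq: Szego} yield
\[
\frac12\norm{X-S}_2^2=\frac12\norm{X}_2^2-\theta(2C^{1/2}-1)\le\tri. \qedhere
\]
\end{proof}

\subsection{Upper bound by free Fisher information}

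\begin{lemma} \label{lem: enlarge}
Under Assumption \ref{ass: main}, a conjugate variable $\xi$ for $X$ over $B$ is also one over $M_0=\Ws(B,A)$.
\end{lemma}

\begin{proof}
Let $D=A_0'\cap M$, which contains $A$. It suffices to check \eqref{eq: conjugate} when the coefficients are products of elements of $B$ and elements $E_D[w]$, where $w$ is a monomial in $B$ and $X$. Let $q_1,\dots,q_L$ be the dyadic partition of unity in $A_0$ with $L=2^k$ parts. The operators $w_L=\sum_lq_lwq_l$ are polynomials in $B$ and $X$. They are uniformly bounded and converge strongly to $E_D[w]$.

Replace each $E_D[w]$ by $w_L$, and apply \eqref{eq: conjugate} over $B$. The left side, and the terms coming from the original occurrences of $X$, converge to the desired expressions. An occurrence $w=w'Xw''$ inside one of the $w_L$ contributes
\[
\sum_{l=1}^L\tau(\alpha_Lq_lw')\,\tau(w''q_l\beta_L),
\]
with $\alpha_L,\beta_L$ uniformly bounded. Each of these traces is $O(1/L)$, so the sum is $O(1/L)$. The number of such occurrences does not depend on $L$, and the lemma follows.
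\end{proof}

\begin{proposition} \label{prop: LSI}
Under Assumption \ref{ass: main}, we have $2\tri\le\Phi_g^*(X:B)$.
\end{proposition}

\begin{proof}
Assume that the conjugate variable $\xi$ exists. By Lemma \ref{lem: enlarge}, $\tau(\xi a)=0$ for $a\in A$. We claim that for $f\in M_I$,
\begin{equation} \label{eq: score on columns}
\tau(\xi\,p_Ife_I)=0,\qquad \tau(\xi\,p_Ifp_IXe_I)=\tau(fp_I)\tau(e_I).
\end{equation}
By normality, we may take $f$ to be a monomial in $M_0$ and $p_IXp_I$. Apply \eqref{eq: conjugate} over $M_0$. For an occurrence of $X$ inside $f$, the second trace in \eqref{eq: conjugate} has the form $\tau(p_I\cdots e_I)$, which vanishes because $e_Ip_I=0$. Only the explicit $X$ in the second expression contributes. This proves \eqref{eq: score on columns}.

For any triangular substitution, it follows that
\[
\ip{\xi,X'-X}=2\sum_I\tau(e_I)\tau(\exp(u_I)-1)\ge2\sum_I\tau(e_I)\tau(u_I).
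\]
The gain is therefore at most
\[
\frac12\norm{X}_2^2-\frac12\norm{X'}_2^2+\ip{\xi,X'-X}=\frac12\norm{\xi-X}_2^2-\frac12\norm{\xi-X'}_2^2\le\frac12\Phi_g^*(X:B). \qedhere
\]
\end{proof}

\subsection{Upper bound by microstates free entropy}

\begin{proposition} \label{prop: microstates}
Under Assumption \ref{ass: main}, we have $\tri\le\chi_g(X\mid Y)$.
\end{proposition}

\begin{proof}
Fix $R$ and a triangular substitution with gain $\Psi_0$. The gain is continuous under bounded strong convergence of $u_I$ and $g_I$. After applying the Kaplansky density theorem and raising the level $k$, we may thus assume that
\begin{equation} \label{eq: polynomial data}
u_I=p_IF_I(Y,e,p_IXp_I)p_I,\qquad g_I=p_IG_I(Y,e,p_IXp_I)e_I,
\end{equation}
where $e=(e_I)_{I\in\cD_k}$, and $F_I=F_I^*$ and $G_I$ are noncommutative polynomials.

\emph{Step 1: Change of variables.} Consider self-adjoint matrices $(x,y)$ and a partition of unity $\tilde e=(\tilde e_I)_{I\in\cD_k}$ by projections in $\M_n$. Let $\tilde p_I$ be the sum of the $\tilde e_J$ with $J$ to the left of $I$. Substituting these into \eqref{eq: polynomial data}, \eqref{eq: substitution}, and \eqref{eq: gain} defines matrices $\tilde u_I,\tilde g_I,x'$ and a real number $\Psi(x,y,\tilde e)$.

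Fix $y$ and $\tilde e$. The map $x\mapsto x'$ translates each diagonal block by a constant, and sends the block $\tilde p_Ix\tilde e_I$ to $\exp(\tilde u_I)\tilde p_Ix\tilde e_I+\tilde g_I$. Here $\tilde u_I$ and $\tilde g_I$ depend only on $\tilde p_Ix\tilde p_I$, that is, on earlier blocks. So the map is a block triangular diffeomorphism of $(\M_n)_{\sa}$. The block indexed by $I$ has $n\tr_n(\tilde e_I)$ complex columns, so the real Jacobian is
\[
\prod_I|\det\exp(\tilde u_I)|^{2n\tr_n(\tilde e_I)}=\exp\Bigl(2n^2\sum_I\tr_n(\tilde e_I)\tr_n(\tilde u_I)\Bigr).
\]
Consequently,
\begin{equation} \label{eq: mean one}
\int\exp\bigl(n^2\Psi(x,y,\tilde e)\bigr)\,d\gamma_1^{(n)}(x)=1.
\end{equation}

\emph{Step 2: Choice of partitions.} For $(x,y)$ bounded by $R$, the function $\Psi$ depends continuously on the joint law of its arguments. It is also Lipschitz in $\tilde e$ for $\norm{\cdot}_2$, uniformly in $n$. Fix $\delta>0$. Choose $\varepsilon\in(0,1)$ such that changing $\tilde e$ by at most $3\varepsilon$ changes $\Psi$ by at most $\delta$. Then choose $L$ with
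\begin{equation} \label{eq: choice of L}
2^{k+1}L^{-1}\log(3/\varepsilon)\le\delta.
\end{equation}
Let $q=(q_1,\dots,q_L)$ be a partition of unity in $A_0$ with $\tau(q_l)=1/L$. It commutes with $e$.

We attach to each $y$ a partition $\tilde q=\tilde q(y)$, and to each $(x,y)$ a partition $\tilde e=\tilde e(x,y)$, as follows. Approximate $Q=\sum_llq_l$ within $\eta$ in $\norm{\cdot}_2$ by a self-adjoint polynomial $P(Y)$. Round the eigenvalues of $P(y)$ to nearest points of $\{1,\dots,L\}$, and let $\tilde q(y)$ be the spectral projections of the result. Define $\tilde e(x,y)$ in the same way from a polynomial in $(X,Y)$.

Any sequence of increasingly accurate microstates gives an embedding of $M$ into a tracial ultraproduct. There the rounded operator is within $2\eta$ of $Q$, and its spectral projections are fixed polynomials in it. The same applies to $\tilde e$. Hence, by choosing $\eta$ small and then $\cO$ small, we can place the law of $(x,y,\tilde q,\tilde e)$ in any prescribed neighborhood of the law of $(X,Y,q,e)$, for all $(x,y)\in\Gamma_R^{(n)}(\cO)$. In particular, we can arrange that
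\begin{equation} \label{eq: good partitions}
\Psi(x,y,\tilde e)\ge\Psi_0-\delta,\qquad \sum_l\tr_n(\tilde q_l)^2\le\frac2L,\qquad \Bigl\lVert\tilde e-\sum_l\tilde q_l\,\tilde e\,\tilde q_l\Bigr\rVert_2\le\varepsilon.
\end{equation}

\emph{Step 3: Union bound.} Fix $y$ and let $\Gamma_y=\{x:(x,y)\in\Gamma_R^{(n)}(\cO)\}$. Take a maximal $3\varepsilon$-separated subset $\mathcal E$ of $\{\tilde e(x,y):x\in\Gamma_y\}$. By \eqref{eq: good partitions}, the tuples $\sum_l\tilde q_l\tilde e\tilde q_l$ with $\tilde e\in\mathcal E$ are $\varepsilon$-separated. Since $\tilde q$ depends only on $y$, they lie in the unit ball of one real Hilbert space of dimension at most $2^{k+1}n^2/L$. Comparing volumes and using \eqref{eq: choice of L} gives $|\mathcal E|\le e^{\delta n^2}$.

Every $x\in\Gamma_y$ satisfies $\Psi(x,y,\tilde e)\ge\Psi_0-2\delta$ for some $\tilde e\in\mathcal E$. By \eqref{eq: mean one} and Markov's inequality,
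\[
\gamma_1^{(n)}(\Gamma_y)\le\exp\bigl(-n^2(\Psi_0-3\delta)\bigr).
\]
The bound is uniform in $y$, and $\delta$ and $R$ were arbitrary. Thus $\chi_g(X\mid Y)\ge\Psi_0$.
\end{proof}

\section{Conclusion of the main proofs} \label{sec: conclusion}

\subsection{The factor theorems}

\begin{proof}[Proof of Theorem \ref{thm: relative}]
Let $B_j=\Ws(B,X_1,\dots,X_{j-1})$, which is diffuse. By Lemma \ref{lem: chain}, the numbers
\[
d_j=\min\bigl(2\chi_g(X_j\mid Y,X_1,\dots,X_{j-1}),\,\Phi_g^*(X_j:B_j)\bigr)
\]
satisfy
\[
\sum_{j=1}^md_j\le\min\bigl(2\chi_g(X\mid Y),\,\Phi_g^*(X:B)\bigr)<\infty.
\]
Apply Propositions \ref{prop: transport}, \ref{prop: LSI}, and \ref{prop: microstates} to $X_j$ over $B_j$. They give a standard semicircular operator $S_j\in B_{j+1}$, free from $B_j$, with $\norm{X_j-S_j}_2^2\le d_j$. Since $B_j$ contains $B$ and $S_1,\dots,S_{j-1}$, the algebras $B,\Ws(S_1),\dots,\Ws(S_m)$ are freely independent.
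\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Repeat the previous proof with $Y$ empty and $B=\C$. For $j=1$, use Theorem \ref{thm: one variable} to obtain $S_1$. That theorem also shows that $\Ws(X_1)$ is diffuse, so the steps $j\ge2$ are unchanged.
\end{proof}

\subsection{Amenable subalgebras of free group factors}

Write $L(\F_\infty)=\Ws(T_1,T_2,\dots)$ for a standard free semicircular family $T$, and let $B$ be an amenable subalgebra. We may assume that $B$ is diffuse. Indeed, adjoining a maximal abelian subalgebra of $B'\cap L(\F_\infty)$ preserves amenability. The resulting algebra contains its relative commutant in a $\mathrm{II}_1$ factor, so it has no minimal projections.

By Connes' theorem \cite{Connes}, $B$ is hyperfinite. Fix a sequence $Y$ of self-adjoint contractions generating $B$, and deterministic families $y^{(n)}$ of self-adjoint contractions in $\M_n$ converging to $Y$ in law. Let $T^{(n)}=(T_j^{(n)})_{j\ge1}$ be independent GUE matrices.

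By asymptotic freeness \cite{V91}, the Kaplansky density theorem, and a diagonal argument, there are random self-adjoint contractions $Y^{(n)}$ such that $(T^{(n)},Y^{(n)})\to(T,Y)$ in law in probability. Any two trace-preserving embeddings of a separable hyperfinite algebra into a matrix ultraproduct are unitarily conjugate (see e.g.\ \cite{Jung}). Choosing measurably a near-minimizer of $U\mapsto\sum_i2^{-i}\norm{U^*Y_i^{(n)}U-y_i^{(n)}}_2$ therefore gives random unitaries $U_n$ for which this sum tends to zero in probability. With $G_j^{(n)}=U_n^*T_j^{(n)}U_n$, we have
\begin{equation} \label{eq: gauge}
(G^{(n)},y^{(n)})\to(T,Y)\quad\text{in law in probability.}
\end{equation}
The matrices $G_j^{(n)}$ need not be Gaussian or independent, because $U_n$ depends on $T^{(n)}$. Fix a free ultrafilter $\cU$ on $\mathbb N$, and let $S^{(n)}$ be a further independent GUE matrix.

\begin{lemma} \label{lem: fresh}
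For every $k\ge0$ and $\eta>0$, there is $j>k$ with
\[
\lim_{n\to\cU}W_2\Bigl((G_1^{(n)},\dots,G_k^{(n)},G_j^{(n)}),\,(G_1^{(n)},\dots,G_k^{(n)},S^{(n)})\Bigr)\le\eta.
\]
\end{lemma}

\begin{proof}
Fix $\varepsilon\in(0,1)$. The unitary group has an $\varepsilon$-net $\mathcal Z_n$ in operator norm with $|\mathcal Z_n|\le(3/\varepsilon)^{2n^2}$. Choose $V_n\in\mathcal Z_n$ measurably within $\varepsilon$ of $U_n$, and put $\widetilde G_j=V_n^*T_j^{(n)}V_n$. Then
\begin{equation} \label{eq: net error}
\mathbb E\norm{\widetilde G_j-G_j^{(n)}}_2^2\le4\varepsilon^2.
\end{equation}
For any $N$ and any Borel set $\Gamma$, a union bound and unitary invariance give
\[
\mathbb P\bigl((\widetilde G_1,\dots,\widetilde G_N)\in\Gamma\bigr)\le|\mathcal Z_n|\,\gamma_N^{(n)}(\Gamma).
\]
Hence $h_g^{(n)}(\widetilde G_1,\dots,\widetilde G_N)\le2\log(3/\varepsilon)$ for every $N$.

Let $\kappa_j^{(n)}\ge0$ be the expected value of $h_g^{(n)}$ on the conditional distribution of $\widetilde G_j$ given $\widetilde G_1,\dots,\widetilde G_{j-1}$. The chain rule gives $\sum_j\lim_{n\to\cU}\kappa_j^{(n)}\le2\log(3/\varepsilon)$. Choose $j>k$ with $\lim_{n\to\cU}\kappa_j^{(n)}\le\varepsilon^2/2$. Applying Proposition \ref{prop: classical}(1) conditionally, we obtain
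\[
\lim_{n\to\cU}W_2\Bigl((\widetilde G_1,\dots,\widetilde G_k,\widetilde G_j),\,(\widetilde G_1,\dots,\widetilde G_k,S^{(n)})\Bigr)\le\varepsilon.
\]
By \eqref{eq: net error} and the triangle inequality, the limit in the lemma is at most $\varepsilon+4\varepsilon\sqrt{k+1}$. Take $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: weak FC}]
Let $\sigma_k=2^{-k/2}$. We will choose indices $j_1<j_2<\cdots$ and put
\[
X_k^{(n)}=\sum_{i=1}^k\sigma_iG_{j_i}^{(n)},\qquad h_k=\lim_{n\to\cU}h_g^{(n)}\bigl(X_k^{(n)}+\sigma_kS^{(n)}\bigr).
\]
Note that $h_0=0$. Since $X_k^{(n)}$ is unitarily conjugate to $\sum_{i\le k}\sigma_iT_{j_i}^{(n)}$, we have $\mathbb E\norm{X_k^{(n)}}_2^2=1-\sigma_k^2$.

Given $j_1,\dots,j_{k-1}$, let $\widetilde S^{(n)}$ be another independent GUE matrix. By Lemma \ref{lem: fresh}, we can choose $j_k$ so that
\[
\lim_{n\to\cU}W_2\bigl(X_k^{(n)},\,X_{k-1}^{(n)}+\sigma_k\widetilde S^{(n)}\bigr)\le2^{-k}\sigma_k.
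\]
The matrix $\sigma_k\widetilde S^{(n)}+\sigma_kS^{(n)}$ has the same distribution as $\sigma_{k-1}S^{(n)}$. So Proposition \ref{prop: classical}(2) gives $h_k\le h_{k-1}+2^{-k}$. Hence $h_k\le1$ for all $k$.

Let $X=\sum_{i\ge1}\sigma_iT_{j_i}\in L(\F_\infty)$. This series converges in norm, and $\norm{X}=2$. Fix a neighborhood $\cO$ of the law of $(X,Y)$, and put
\[
\Gamma_n=\{x:(x,y^{(n)})\in\Gamma_3^{(n)}(\cO)\}.
\]
The norm of a GUE matrix tends to $2$ in probability. Together with \eqref{eq: gauge}, this shows that for sufficiently large fixed $k$,
\[
\mathbb P\bigl(X_k^{(n)}+\sigma_kS^{(n)}\in\Gamma_n\bigr)\to1.
\]
Proposition \ref{prop: classical}(3) now yields
\[
\liminf_{n\to\infty}\Bigl(-\frac1{n^2}\log\gamma_1^{(n)}(\Gamma_n)\Bigr)\le h_k\le1.
\]
Since $\cO$ was arbitrary, $\chi_g(X\mid Y)\le1$. By Theorem \ref{thm: relative}, the algebra $\Ws(B,X)\subseteq L(\F_\infty)$ contains a semicircular operator $S$ free from $B$. Any Haar unitary in the diffuse algebra $\Ws(S)$ has the required property.
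\end{proof}

\end{document}
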